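\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Lsp}{\operatorname{Lsp}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\pa}{\partial}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{def1}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\title{Spectral Rigidity of the Ellipsoid without Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

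\begin{abstract}
We show that an ellipsoid in $\R^n$ with distinct semi-axes has no nontrivial isospectral deformations. The dimension is arbitrary, no symmetry is imposed, and the deformation need only be continuous in its parameter. The boundary condition may be Dirichlet, Neumann or Robin, with a Robin function which deforms along with the domain. The same rigidity holds for the length spectrum. Deformations which break the symmetry are inaudible to first order, so we use quasimodes to produce a second order invariant, whose poles at the resonances of the billiard map have a sign. The other main ingredient is a linearized Birkhoff theorem in every dimension, which we prove by analytic continuation along a principal ellipse.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

The purpose of this paper is to prove that ellipsoids with distinct axes are spectrally rigid among all smooth domains. Let $n=d+1\geq 2$ and
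\[
E=\Big\{x\in\R^n:\ \sum_{k=0}^d \frac{x_k^2}{a_k}\leq 1\Big\},\qquad 0<a_0<a_1<\dots<a_d .
\]
A \emph{continuous deformation} of $E$ is a family of bounded domains $\Omega_t$, $0\le t\le 1$, with $\Omega_0=E$, whose boundaries are the images of a continuous path of embeddings in $C^\infty(\pa E,\R^n)$. Let $K_t$ be real functions on $\pa\Omega_t$ whose pullbacks form a continuous path in $C^\infty(\pa E)$. We consider the eigenvalue problem
\begin{equation}\label{PDE}
\begin{cases}
-\Delta u=\Lambda u & \text{in }\Omega_t,\\
\pa_\nu u=K_tu & \text{on }\pa\Omega_t,
\end{cases}
\end{equation}
where $\nu$ is the outward unit normal. We write $\Spec(\Delta_t)$ for the set of eigenvalues of \eqref{PDE}. Everything below applies equally if the Dirichlet condition is imposed for all $t$.

\begin{theo}\label{main}
Let $\Omega_t$ be a continuous deformation of $E$. If $\Spec(\Delta_t)\subset\Spec(\Delta_0)$ for all $t$, then every $\Omega_t$ is congruent to $E$.
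\end{theo}

Our starting point is the work of Vig \cite{Vig}, which followed Guillemin--Melrose \cite{GM} and Hezari--Zelditch \cite{HZ12}. There $n=2$, the deformation is $C^1$ and keeps the symmetries of the ellipse, and the conclusion is that the first variations of the domain and of $K_t$ vanish. Theorem \ref{main} holds in all dimensions, requires no symmetry, and shows that the deformation of the domain is itself trivial.

The symmetry assumption cannot be removed by a better computation of first variations. By Hadamard's formula, the first variation of the sum of the eigenvalues issuing from an eigenspace is the integral of the normal velocity $\dot\rho$ against a certain function on $\pa E$. For the Dirichlet or Neumann problem, this function is even in each of $x_0,\dots,x_d$. Thus the first variation of every spectral trace vanishes on $2^n-1$ of the $2^n$ parity components of $\dot\rho$. We detect these components at second order. The argument also applies to the set $\Lsp(\Omega)$ of lengths of periodic billiard orbits.

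\begin{theo}\label{length}
Let $\Omega_t$ be a continuous deformation of $E$. If $\Lsp(\Omega_t)\subset\Lsp(E)$ for all $t$, then every $\Omega_t$ is congruent to $E$.
\end{theo}

Both results depend on a linear statement of independent interest. In Section \ref{Billiards} we describe compact bands $U_r\subset\pa E$ around the shortest principal ellipse, together with invariant tori of the billiard map lying over them. On each torus the map is a translation $\theta\mapsto\theta+\omega$. A parameter $\lambda>0$ measures the distance from the torus to the glancing directions, and $\vartheta$ denotes the angle between a ray and the boundary.

\begin{theo}\label{linear}
Let $\rho$ be a real continuous function on a band $U_r$ and let $\lambda_1>0$. The following are equivalent.
\begin{enumerate}
\item[(i)] On every torus over $U_r$ with $\lambda<\lambda_1$, the Fourier coefficients of $\rho\sin\vartheta$ vanish at all $m\in\Z^d\setminus0$ with $m\cdot\omega\in2\pi\Z$.
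\item[(ii)] The function $\rho$ is the restriction of the normal velocity of a smooth family of ellipsoids through $E$.
\end{enumerate}
If moreover $\rho\sin\vartheta$ has mean zero on these tori, then $\rho$ is the normal component of a Killing field of $\R^n$.
\end{theo}

Condition (i) is Poincar\'e's first order condition for the persistence of integrability. Theorem \ref{linear} is therefore an infinitesimal Birkhoff theorem for ellipsoids.

\begin{rema}
These are theorems about deformations. We do not prove that $E$ is determined by its spectrum, or isolated in its isospectral class. We do not treat repeated semi-axes, and we make no claim about the Robin function, which is allowed to vary but is not recovered.
\end{rema}

\subsection{Schematic outline}
Section \ref{Background} discusses earlier work. Section \ref{Billiards} constructs action angle coordinates for the ellipsoid. In Section \ref{Variation}, we show that if an isospectral deformation has size $\epsilon$ on a band, then its resonant Fourier coefficients are $O(\epsilon^{1.03})$. Section \ref{Converting} shows that these coefficients control the high frequencies of a function on the band, and reduces Theorem \ref{linear} to Lemma \ref{jet}, a statement about the principal ellipse. Theorems \ref{main} and \ref{length} follow by compactness in Section \ref{Proofs}. The proof of Lemma \ref{jet} occupies Section \ref{proof of lemma}.

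\section{Background}\label{Background}

Kac's question \cite{Kac} is whether the eigenvalues of a domain determine its shape. For smooth domains, it is not known in general whether an isospectral \emph{deformation} must be trivial. Ellipses and ellipsoids are the basic test cases, since their billiards are integrable.

Much is now known in the plane. Kaloshin and Sorrentino \cite{KS}, extending \cite{ADK}, proved a local Birkhoff conjecture and deduced that ellipses are length spectrally rigid. Hezari and Zelditch \cite{HZ22} showed that nearly circular ellipses are spectrally determined, and Koval \cite{Ko} proved local spectral uniqueness for almost every ellipse. Huang \cite{Hu} recently proved a local Birkhoff theorem for every noncircular ellipse and every interval of rotation numbers, and the preprints \cite{OAI} treat planar tables with a full collar of caustics. Deformation rigidity within a symmetry class is proved near the disk in \cite{DKW} and near ellipses in \cite{FKS}.

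In higher dimensions, the available results for ellipsoids with distinct axes rely on symmetry. Hezari and Zelditch \cite{HZ10} determine generic analytic domains with the symmetries of an ellipsoid among other such domains. The work closest to ours is that of Popov and Topalov \cite{PT11, PT12, PT16}. They showed by means of quasimodes that the actions of KAM tori are preserved under $C^1$ isospectral deformations, and they obtained infinitesimal rigidity of the ellipsoid in $\R^3$. Their conclusion comes from a Radon transform, which sees only the symmetric part of the deformation. They also point out in \cite{PT16} that passing from infinitesimal rigidity to rigidity is difficult, because invariant tori can be destroyed. We know of no earlier spectral rigidity theorem for these ellipsoids, even an infinitesimal one, which allows arbitrary deformations when $n\geq3$. The theorems of Berger and Gruber \cite{Be, Gr} that only quadrics have caustics do not apply, since invariant tori need not produce a caustic when $n\ge 3$.

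We borrow several ideas. The observation that a continuous family of quasimodes cannot cross a spectral gap is from \cite{PT12}. Normalizing a perturbation against the trivial directions and then interpolating is the scheme of \cite{ADK, KS}. Complex singularities were used for the planar linear problem in \cite{KS}, and for $n=2$ the equivalence in Theorem \ref{linear} is contained in \cite{Hu}. Two devices in Section \ref{proof of lemma} also appear in \cite{Hu}: continuation by a Volterra equation, and differentiation of a relation between paired singularities with respect to the caustic. In higher dimensions the transversal oscillations twist the linear equations, which are then no longer sums over periodic orbits of the planar billiard. We handle this with a sampling inequality, which also gives the compactness needed for the nonlinear problem.

\section{Billiards}\label{Billiards}

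We write $\T^d=\R^d/2\pi\Z^d$. When $d=1$, all objects with an index $j\geq2$ are absent. General references for this section are \cite{Ta, DR}.

\subsection{Elliptic coordinates}
Let $P(z)=\prod_{k=0}^d(a_k-z)$. Jacobi's coordinates $\mu_0\le a_0\le\mu_1\le a_1\le\dots\le\mu_d\le a_d$ are defined by
\[
1-\sum_{k=0}^d\frac{x_k^2}{a_k-z}=\frac{\prod_{j=0}^d(\mu_j-z)}{P(z)}.
\]
They satisfy
\begin{equation}\label{jacobi}
x_k^2=\frac{\prod_j(a_k-\mu_j)}{\prod_{l\neq k}(a_k-a_l)},\qquad
\Big|\sum_jp_j\,d\mu_j\Big|^2=\sum_j\frac{4P(\mu_j)p_j^2}{\prod_{i\neq j}(\mu_i-\mu_j)}.
\end{equation}
The boundary is $\{\mu_0=0\}$. Differentiating the defining identity at $z=0$ shows that on $\pa E$,
\begin{equation}\label{Pi}
\Pi:=\mu_1\cdots\mu_d=P(0)\sum_k x_k^2/a_k^2 .
\end{equation}
We substitute
\[
\mu_1=a_0\sin^2\phi+a_1\cos^2\phi,\qquad \mu_j=a_j-y_j^2,\quad y_j^2<a_j-a_{j-1}\quad(j\geq2).
\]
In \eqref{jacobi} we choose the square roots for which $x_0$, $x_1$ and $x_j$ are positive analytic multiples of $\cos\phi$, $\sin\phi$ and $y_j$. Then $(\phi,y)$ are analytic coordinates on an open dense subset of $\pa E$. This subset is exhausted by the bands
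\[
U_r=\{|y_j|\leq r_j,\ 2\le j\le d\},\qquad 0<r_j<\sqrt{a_j-a_{j-1}}.
\]
Near the principal ellipse $\Gamma=\{y=0\}$ we have, with constants $C_j>0$,
\begin{equation}\label{near Gamma}
x_0=\sqrt{a_0}\cos\phi+O(|y|^2),\quad x_1=\sqrt{a_1}\sin\phi+O(|y|^2),\quad x_j=C_jy_j\sqrt{a_j-\mu_1}+O(|y|^3).
\end{equation}

\subsection{Action angle coordinates}
Our tori are labelled by
\[
u=(u_1,\dots,u_d)\in\mathcal U=(0,a_0)\times\prod_{j\geq2}(0,a_j-a_{j-1}),\qquad u_1=\lambda^2 .
\]
Let $\mathcal U'$ be the same product with the left endpoints included, and let $\mathcal U_r=\{u\in\mathcal U: u_j\leq r_j^2,\ j\ge2\}$. Put $c_1=u_1$ and $c_j=a_j-u_j$ for $j\geq2$. Define
\[
R(z)=\prod_{l=1}^d(c_l-z),\qquad R_l(z)=\frac{R(z)}{c_l-z},\qquad p(z)=\frac12\sqrt{\frac{R(z)}{P(z)}}.
\]
By \eqref{jacobi} and Lagrange interpolation, the closed forms $\sum_j\pm p(\mu_j)d\mu_j$ have length one. The corresponding rays are tangent to the confocal quadrics with parameters $c_1,\dots,c_d$. Along a chord of $E$, the coordinate $\mu_0$ rises from $0$ to $\lambda^2$ and returns. Reflection changes only the sign of $p(\mu_0)$, and the angle with the boundary satisfies
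\begin{equation}\label{angle}
\sin^2\vartheta=R(0)/\Pi .
\end{equation}
The tangential parts $\xi_1d\phi+\sum_{j\ge2}\xi_jdy_j$ with $\xi_1>0$ form an invariant torus in $T^*\pa E$, given by
\[
\xi_1^2=(\mu_1-\lambda^2)\prod_{l\geq2}\frac{c_l-\mu_1}{a_l-\mu_1},\qquad
\xi_j^2=(u_j-y_j^2)b_j^2,\qquad b_j^2=-\frac{R_j(\mu_j)}{\prod_{k\neq j}(a_k-\mu_j)}>0 .
\]
We take $b_j>0$ and parametrize the torus by $\psi\in\T^d$, where
\[
\phi=\psi_1,\qquad y_j=\sqrt{u_j}\cos\psi_j,\qquad \xi_j=-\sqrt{u_j}\,b_j\sin\psi_j .
\]
It lies over $U_r$ exactly when $u\in\mathcal U_r$.

Write $y_1=\phi$. The actions are $I_j=\frac1{2\pi}\oint\xi_jdy_j$. The angles are $\theta=\nabla_IW$, where $W=\sum_j\int\xi_jdy_j$, the integrals start at $\psi_j=0$, and the derivative is taken at fixed $y$. Define a matrix $\sigma$ by $(\pa_{u_l}\xi_j)\,dy_j=\sigma_{lj}\,d\psi_j$ and let $\bar\sigma$ be its average over $\T^d$. Then
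\begin{equation}\label{angles}
\bar\sigma_{lj}=\frac{\pa I_j}{\pa u_l},\qquad d\theta=\bar\sigma^{-1}\sigma\,d\psi .
\end{equation}

\begin{lemm}\label{action angle}
The functions $I(u)$ and $\theta(\psi;u)$ are analytic for $u$ in a neighborhood of $\mathcal U'$. On $\mathcal U'$, the map $I$ is a local diffeomorphism and each $\theta(\cdot\,;u)$ is a diffeomorphism of $\T^d$. Every component of $\sigma^{-1}(1,0,\dots,0)^T$ is nowhere zero and is even in each of $\psi_2,\dots,\psi_d$.
\end{lemm}

\begin{proof}
Since $\pa_{c_l}\log|\xi_j|=\frac12(c_l-\mu_j)^{-1}$, we have
\[
\sigma_{lj}=\pm N_jR_l(\mu_j),\qquad N_1=\frac{\xi_1}{2R(\mu_1)},\qquad N_j=-\frac{b_j}{2R_j(\mu_j)}\quad(j\geq2),
\]
with the plus sign only for $l=1$. The $N_j$ are analytic and nonzero for $u\in\mathcal U'$, and $\sigma$ is even in each $\psi_j$. The $c_l$ are distinct, so the $R_l$ form a basis of the polynomials of degree less than $d$. The $\mu_j$ are also distinct, and hence $\det\sigma\neq0$. The $j$th column of $\sigma$ depends only on $\psi_j$, so $\det\bar\sigma$ is the average of $\det\sigma$ and is nonzero. By \eqref{angles}, $\theta(\cdot\,;u)$ is a local diffeomorphism homotopic to the identity, and therefore a diffeomorphism.

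If $\sigma X=(1,0,\dots,0)^T$, then $\sum_jX_jN_j(c_1-\mu_j)Q(\mu_j)=0$ for every polynomial $Q$ of degree at most $d-2$. If one $X_j$ were zero, the others would vanish as well by Vandermonde's determinant.
\end{proof}

\subsection{The frequency map}
By Jacobi's theorem on complete integrals, the billiard map is $(\theta,I)\mapsto(\theta+\omega,I)$, where
\begin{equation}\label{omega}
\omega=-\nabla_IL,\qquad L=2\int_0^{\lambda^2}p(z)\,dz .
\end{equation}
We write $L''$ for the Hessian of $L$ in $I$. Scaling the integral gives $L=u_1^{3/2}\ell(u)$, with $\ell$ analytic and positive on $\mathcal U'$. Hence $\omega$ is an odd analytic function of $\lambda$, and
\begin{equation}\label{glancing}
\omega=\lambda\,\omega^0+O(\lambda^3),\qquad L''(m,m)=\frac{(m\cdot\omega^0)^2}{3\ell\lambda}+O(\lambda|m|^2),\qquad
\omega^0=-\tfrac32\,\ell\,\nabla_Iu_1\big|_{\lambda=0}.
\end{equation}
These estimates are locally uniform in $u_2,\dots,u_d$, including at $u_j=0$.

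We need Kolmogorov nondegeneracy. Results of this type are in \cite{PT11, DR}, and we include a short proof.

\begin{lemm}\label{kolmogorov}
The matrix $L''$ is invertible on $\mathcal U$.
\end{lemm}

\begin{proof}
Fix $v\in\R^d\setminus0$. We show that $v\cdot\omega$ has no critical point. The curve $Y^2=R(z)P(z)$ has genus $d$. Let $A_1,\dots,A_d$ be disjoint cycles around the intervals $[a_0,a_1],[c_2,a_2],\dots,[c_d,a_d]$, and let $0^\pm$ be the points over $z=0$. The polynomial $\dot R=v\cdot\nabla_IR$ is nonzero and has degree less than $d$. The $A_j$ period of $\dot R\,dz/Y$ is a fixed multiple of $v_j$. By \eqref{omega}, its integral from $0^-$ to $0^+$ around the branch point $c_1$ is a fixed nonzero multiple of $v\cdot\omega$.

Choose $l$ with $\dot R(c_l)\neq0$. The differential $\pa_{c_l}(\dot R\,dz/Y)$ has zero $A_j$ periods, and its only singularity is a double pole at $c_l$. Cutting along the $A_j$ leaves a surface of genus zero. There the differential equals $dF$, where $F$ has a simple pole at $c_l$ and constant jumps across the cuts. We must show that $F(0^+)\neq F(0^-)$.

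There is a real polynomial $Q\neq0$ of degree at most $d$ such that $\varpi=Q\,dz/(zY)$ has zero $A_j$ periods. It has a zero in the interior of each of the $d$ intervals, and so has no other zeros. Thus $\varpi$ does not vanish at $c_l$, and its only poles are at $0^\pm$, with opposite nonzero residues. Since the jumps of $F$ are constant, the residues of $F\varpi$ sum to zero. The residue at $c_l$ is nonzero, so $F(0^+)\neq F(0^-)$.
\end{proof}

\begin{def1}
A \emph{resonance} is a pair $(m,u)\in(\Z^d\setminus0)\times\mathcal U$ with $m\cdot\omega(u)\in2\pi\Z$. It is \emph{twisting} if $L''(m,m)\geq|m|^2$ at $u$. For $g\in C(U_r)$ and $u\in\mathcal U_r$ we put
\[
\hat g(m,u)=\frac1{(2\pi)^d}\int_{\T^d}g(x(\theta,u))e^{-im\cdot\theta}d\theta,
\]
where $x(\theta,u)\in\pa E$ is the footpoint.
\end{def1}

Given $\eta>0$, it follows from \eqref{glancing} that a resonance with $|m\cdot\omega^0|\geq\eta|m|$ is twisting once $\lambda$ is small in terms of $\eta$.

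To a normal displacement $\rho$ we associate $g=\rho/\sqrt\Pi$. By \eqref{angle}, $\rho\sin\vartheta=\sqrt{R(0)}\,g$, and $R(0)$ is constant on each torus. By \eqref{Pi}, the normal velocities of families of ellipsoids correspond to the space
\[
\mathcal Q=\{F/\Pi:\ F\text{ is a real polynomial in $x$ of degree at most }2\}.
\]
Since the $a_k$ are distinct, the Killing fields correspond bijectively to the subspace $\mathcal Q_0$ spanned by the functions $x_k/\Pi$ and $x_kx_l/\Pi$ with $k\neq l$.

\section{Variation of the Billiard Map and Quasimodes}\label{Variation}

In this section $r$ is fixed, and $\Omega_t$, $0\le t\le t_1$, is a continuous family of smooth domains with positively curved boundary. We do not require $\Omega_0=E$. We assume only that $\pa\Omega_t$ contains the graph $\{x+\rho_t(x)\nu_x\}$ over a fixed neighborhood of $U_r$ in $\pa E$, where $t\mapsto\rho_t$ is continuous in $C^\infty$ and $\rho_0=0$ on $U_r$. We also assume one of the following.
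\begin{enumerate}
\item[(S)] All the sets $\Spec(\Delta_t)$ lie in one set which has $O(\Lambda^{n/2})$ points in $[-\Lambda,\Lambda]$.
\item[(L)] All the sets $\Lsp(\Omega_t)$ lie in one set of measure zero.
\end{enumerate}
For $0<\tau\le t_1$, put
\[
g_t=\rho_t/\sqrt\Pi,\qquad \epsilon=\epsilon(\tau)=\max_{0\le t\leq\tau}\ \max_{U_r}|g_t| .
\]

\begin{prop}\label{small}
For each compact set $\mathcal K\subset\mathcal U_r$ there is a constant $C$ with the following property. If $\tau$ is small, $t\leq\tau$, $u_*\in\mathcal K$, and either $m=0$ or $(m,u_*)$ is a twisting resonance, then
\[
|\hat g_t(m,u_*)|\leq C\epsilon^{1.03}.
\]
\end{prop}

We may assume $\epsilon>0$, and we set $\delta=\epsilon^{0.99}$ and $I_*=I(u_*)$. In this section, a function is said to be $O(\delta^a)$ if it and \emph{each of its derivatives} are bounded by constants times $\delta^a$. Constants are independent of $\tau$, $t$, $u_*$ and $m$. The $\rho_t$ are bounded in $C^\infty$, so interpolation gives $\rho_t=O(\delta)$ on $U_r$. By Taylor's formula, this remains true within distance $C\delta^{1/100}$ of $U_r$. On the same set, $\rho_0=O(\delta^N)$ for every $N$.

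\subsection{The generating function}
We regard the billiard map $B_t$ of $\Omega_t$ as a map of oriented lines, so that the phase space does not depend on $t$. The space of lines is $T^*S^d$. Its Liouville form is $\alpha=-x\cdot dv$, where $v$ is the direction of the line and $x$ is any point on it. If $v$ is reflected to $v'$ at $x\in\pa\Omega_t$, then $v-v'$ is normal to $\pa\Omega_t$, and so
\[
B_t^*\alpha-\alpha=dG,\qquad G=x\cdot(v-v').
\]
We give a line the coordinates $(\theta,I)$ of the covector at which it leaves $E$. Since $\alpha=v\cdot dx-d(x\cdot v)$, we have $\alpha=I\cdot d\theta+d\Psi$ for a fixed single valued function $\Psi$.

On a small fixed neighborhood of $\{I=I_*\}$ and for small $t$, the map $B_t:(\theta,I)\mapsto(\theta',I')$ is $C^1$ close to the billiard map of $E$. We can therefore define $w_t$ by
\begin{equation}\label{def w}
G+\Psi-\Psi\circ B_t=I'\cdot(\theta'-\theta)+L(I')+w_t(\theta,I').
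\end{equation}
Then $I'=I+\pa_\theta w_t$ and $\theta'=\theta+\omega(I')-\pa_{I'}w_t$. For $E$ itself $w=0$, since the length of a chord is $L$ plus the increment of $W$.

Suppose that the boundary moves smoothly with normal velocity $\dot\rho$, and differentiate with the incoming line fixed. The quantity $\dot G-\alpha(\dot B)$ equals $\dot w(\theta,I')$ by \eqref{def w}, and equals $\dot x\cdot(v-v')$ by the definition of $G$. Thus
\begin{equation}\label{first variation}
\dot w=2\dot\rho\sin\vartheta .
\end{equation}
Integrating along the graphs of $s\rho_t$, $0\leq s\leq1$, we find that for $|I-I_*|\leq\delta^{1/100}$,
\begin{equation}\label{w}
w_t(\theta,I)=2\sqrt{R(0)}\,g_t(x(\theta,u))+O(\delta^2)=O(\delta),\qquad w_0=O(\delta^N)\ \text{ for all }N.
\end{equation}
We write $\hat w_t(m,I)$ for the Fourier coefficients of $w_t$ in $\theta$. Since $0.99\cdot1.05>1.03$, Proposition \ref{small} will follow from the estimate
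\begin{equation}\label{goal}
|\hat w_t(m,I_*)|\leq C\delta^{21/20}.
\end{equation}
For $|m|>\delta^{-1/20}$ this is a consequence of smoothness, so we assume that $|m|\leq\delta^{-1/20}$.

\subsection{A parametrix near an invariant torus}
The next lemma is the standard reduction of an eigenvalue problem to a monodromy operator; see \cite{CP, SZ} and \cite[Section 3]{PT12}. We recall the construction in terms of plane waves, as in the duality of \cite{EP}, since this makes the dependence on $t$ transparent. For $\mathfrak m\in\R^d$, let $L^2_{\mathfrak m}$ be the space of functions satisfying $f(\theta+2\pi l)=e^{2\pi i\mathfrak m\cdot l}f(\theta)$ for $l\in\Z^d$, with the norm of $L^2(\T^d)$.

\begin{lemm}\label{parametrix}
There are a vector $\mathfrak m$ and a constant $\mathfrak c$ of modulus one, both independent of $t$, and operators on $L^2_{\mathfrak m}$ of the form
\[
\mathcal M_tf(\theta')=\frac1{(2\pi h)^d}\iint e^{\frac ih(J\cdot(\theta'-\theta)+L(J)+w_t(\theta,J))}\,\mathfrak a_t(\theta,J;h)f(\theta)\,d\theta\,dJ
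\]
with the following properties. The amplitude is a classical symbol which depends continuously on $t$. Near $J=I_*$, its principal part is $\mathfrak c\,|\det(1-\pa_\theta\pa_Jw_t)|^{1/2}$. If $\|f\|=1$ and $f$ is microlocalized in a small fixed neighborhood of $\{I=I_*\}$, then uniformly in $t$,
\[
\|\mathcal M_tf\|=1+O(h^\infty),\qquad \dist(h^{-2},\Spec(\Delta_t))\leq Ch^{-C}\|\mathcal M_tf-f\|+O(h^\infty).
\]
\end{lemm}

\begin{proof}
For $F\in L^2(S^d)$, the function
\[
\mathcal WF(x)=(2\pi h)^{-d/2}\int_{S^d}e^{ix\cdot v/h}F(v)\,dv
\]
solves $(h^2\Delta+1)\mathcal WF=0$. Let $F$ be microlocalized near our torus. Each line concerned meets $\pa\Omega_t$ exactly twice, and transversally. Apply the boundary operator, which is either restriction or $h\pa_\nu-hK_t$, and split the integral according to the sign of $v\cdot\nu$. Modulo $O(h^\infty)$ the result is $T_+F+T_-F$. Here $T_+$ and $T_-$ are elliptic Fourier integral operators, associated with the maps taking a line to its exit and entry covectors. Using a microlocal inverse, put $M_t=-T_-^{-1}T_+$. This operator quantizes $B_t$ and adds $G$ to the phase of a Lagrangian state. The principal amplitudes of $T_\pm$ are $1$ or $iv\cdot\nu$, so the principal symbol of $M_t$ has locally constant argument.

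Outside the convex set $\Omega_t$, the function $\mathcal WF$ splits modulo $O(h^\infty)$ into an outgoing and an incoming solution. The outgoing part of $\mathcal WF$ plus the incoming part of $\mathcal WM_tF$ satisfies the boundary condition modulo $O(h^\infty)$. As $K_t$ is real, Green's formula shows that its flux through a large sphere is $O(h^\infty)$. The fluxes of the two parts are the same multiple of $\|F\|^2$ and $-\|M_tF\|^2$. Hence $M_t$ is microlocally unitary.

For $\chi\in C_0^\infty(\operatorname{int}\Omega_t)$, the operator $\mathcal W^*\chi\mathcal W$ is pseudodifferential, and its principal symbol is the integral of $\chi$ over the line. Thus $\|\mathcal WF\|_{L^2(\Omega_t)}\geq c\|F\|$. The boundary data of $\mathcal WF$ are $T_-(F-M_tF)+O(h^\infty)$. Subtracting an $H^2$ function with these data gives an element of the domain of $\Delta_t$, at a cost of $Ch^{-C}\|F-M_tF\|+O(h^\infty)$. The spectral theorem then bounds the distance to the spectrum.

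Finally, we conjugate $M_t$ by a microlocally unitary Fourier integral operator which quantizes the fixed chart $(\theta,I)$ and has locally constant principal symbol. Such an operator acts on $L^2_{\mathfrak m}$, where $\mathfrak m$ is determined by the Maslov class of the torus \cite{CdV}. By \eqref{def w}, the conjugated operator has the stated phase. Unitarity determines the modulus of its principal amplitude, and the argument is constant.
\end{proof}

\subsection{A second order invariant}
We call $I$ \emph{$\gamma$-Diophantine} if $|e^{il\cdot\omega(I)}-1|\geq\gamma|l|^{-n}$ for all $l\in\Z^d\setminus0$.

\begin{lemm}\label{second order}
Assume {\rm(S)} and fix $c,C>0$. If $|I-I_*|\leq C\delta^{1/10}$ and $I$ is $c\delta^{2/5}$-Diophantine, then for $t\le\tau$,
\begin{equation}\label{invariant}
\Big|\hat w_t(0,I)+\sum_{l\neq0}\frac{L''(l,l)\,|\hat w_t(l,I)|^2}{8\sin^2(l\cdot\omega(I)/2)}\Big|\leq C'\delta^{7/5}.
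\end{equation}
\end{lemm}

\begin{proof}
By (S), we can choose $h\in[\delta^2,2\delta^2]$ such that
\begin{equation}\label{gap}
\dist(h^{-2},\Spec(\Delta_t))\geq h^n\qquad\text{for all }t.
\end{equation}
Choose $\tilde I\in h(\Z^d+\mathfrak m)$ within distance $Ch$ of $I$, and write $\omega=\omega(I)$ and $\tilde\omega=\omega(\tilde I)$. Fix a large integer $N$. We construct an eigenfunction of $\mathcal M_t$ modulo $O(h^N)$ which is continuous in $t$. We will use the following consequence of the Diophantine condition: if $F=O(\delta^a)$ has mean zero, then the equation $\Phi(\theta\pm\omega)-\Phi(\theta)=F(\theta)$ has a solution $\Phi=O(\delta^{a-2/5})$ of mean zero.

\emph{The phase.} Let $S=\tilde I\cdot\theta+\Phi(\theta)$, with $\Phi=O(\delta^{3/5})$ periodic. The operator $\mathcal M_t$ takes a WKB state with phase $S$ to one with phase $\tilde I\cdot\theta'+\Phi'(\theta')$, where
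\[
\Phi'(\theta+\tilde\omega)=\operatorname*{crit}_{X,\,\Xi}\Big[\Phi(\theta+X)+\Xi\cdot(\tilde\omega-X)+L(\tilde I+\Xi)+w_t(\theta+X,\tilde I+\Xi)\Big].
\]
The critical point $(X,\Xi)$ is $O(\delta^{3/5})$, so it lies in the region where \eqref{w} holds. Put $F=\Phi+w_t(\cdot,\tilde I)$. Taylor's formula gives
\[
\Phi'(\cdot+\tilde\omega)=L(\tilde I)+F+\mathcal N(\Phi),\qquad
\mathcal N(\Phi)=\tfrac12L''(\nabla F,\nabla F)+\nabla F\cdot\pa_Iw_t+O(\delta^{9/5}).
\]
The derivative of $\mathcal N$ in a direction $\dot\Phi$ is $\dot\Phi(\theta+X)-\dot\Phi(\theta)$. Hence a change $O(\delta^a)$ in $\Phi$ produces a change $O(\delta^{a+3/5})$ in $\mathcal N(\Phi)$.

We want $\Phi'=\Phi+L(\tilde I)+A_t$ for a constant $A_t$. This is the equation
\[
\Phi(\cdot+\omega)-\Phi+A_t=w_t(\cdot,\tilde I)+\mathcal N(\Phi)+\Phi(\cdot+\omega)-\Phi(\cdot+\tilde\omega).
\]
Starting from $\Phi=0$, we insert the current $\Phi$ on the right, let $A_t$ be the mean of the right side, and solve for the next $\Phi$ on the left. The first iterate is $O(\delta^{3/5})$. Since $|\tilde\omega-\omega|\le C\delta^2$, each correction is smaller than the previous one by a factor $\delta^{1/5}$. After a number of steps depending only on $N$, the equation holds modulo $O(h^{N+1})$. The resulting $\Phi$ and $A_t$ are continuous in $t$.

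The final $\Phi$ differs from the first iterate by $O(\delta^{4/5})$. Up to this error, $F$ has the nonconstant Fourier coefficients $\hat w_t(l,I)/(1-e^{-il\cdot\omega})$. Also $\nabla F\cdot\pa_Iw_t=O(\delta^{8/5})$. By Parseval's identity, $A_t$ differs from the expression inside the absolute value in \eqref{invariant} by at most $C\delta^{7/5}$. It remains to prove that $|A_t|\leq C\delta^2$.

\emph{The amplitude.} For periodic $a=O(1)$, stationary phase gives
\[
\mathcal M_t(ae^{iS/h})=\mathfrak c\,e^{i(L(\tilde I)+A_t)/h}e^{iS/h}\big(a(\cdot-\omega)+\mathcal R_ta\big)+O_{L^2}(h^N).
\]
The linear operator $\mathcal R_t$ is continuous in $t$ and takes functions which are $O(\delta^b)$ to functions which are $O(\delta^{b+3/5})$. We solve $a(\cdot-\omega)+\mathcal R_ta=z_ta$ modulo $O(h^N)$, with $a$ of mean one. To do so, we start from $a=1$ and iterate the relations
\[
z_t=1+\operatorname{mean}(\mathcal R_ta),\qquad a(\cdot-\omega)-a=(z_t-1)a-\mathcal R_ta .
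\]
Again each step gains a factor $\delta^{1/5}$. We obtain $a=1+O(\delta^{1/5})$ and a continuous function $z_t=1+O(\delta^{3/5})$. The state $f=ae^{iS/h}$ satisfies
\[
\mathcal M_tf=\zeta_tf+O_{L^2}(h^N),\qquad \zeta_t=\mathfrak c\,z_t\,e^{i(L(\tilde I)+A_t)/h}.
\]

\emph{The spectral gap.} By Lemma \ref{parametrix}, $|\zeta_t|=1+O(h^N)$. If $\zeta_t$ were a positive real number for some $t\le\tau$, the same lemma would contradict \eqref{gap}, provided $N$ is large. So a continuous argument of $\zeta_t$ varies by less than $2\pi$ on $[0,\tau]$. As $z_t$ stays close to $1$, we get $|A_t-A_0|\leq Ch\le 2C\delta^2$. Finally $|A_0|\leq C\delta^2$ by \eqref{w}.
\end{proof}

\subsection{Proof of Proposition \ref{small} for the Laplace spectrum}
By Lemma \ref{kolmogorov}, we can use $\omega$ as a coordinate near $I_*$. Consider a segment of length $s_1\leq1$ along which $l\cdot\omega$ has slope at least $s_2$, where $s_2\leq1$. The proportion of the segment on which $|e^{il\cdot\omega}-1|<\gamma|l|^{-n}$ is at most
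\begin{equation}\label{measure}
C\gamma|l|^{-n}/(s_1s_2),
\end{equation}
and $|l|^{-n}$ is summable over $\Z^d\setminus0$.

It follows that for small $c$, each ball of radius $\delta^{1/3}$ contains a $c\delta^{1/3}$-Diophantine point. At such a point the sum in \eqref{invariant} is at most $C\delta^{4/3}$ in absolute value. Since $\nabla_I\hat w_t(0,I)=O(\delta)$, we obtain
\begin{equation}\label{mean}
|\hat w_t(0,I)|\leq C\delta^{4/3}\qquad\text{whenever }|I-I_*|\leq C\delta^{1/10}.
\end{equation}
This proves \eqref{goal} for $m=0$.

Now let $(m,u_*)$ be a twisting resonance. Consider the cylinder of frequencies
\[
\omega=\omega(I_*)+v+s\frac m{|m|},\qquad v\perp m,\quad|v|\leq\delta^{1/10},\quad|s|\leq\delta^{2/5}.
\]
If $l\in\Z^d$ is not parallel to $m$, its component orthogonal to $m$ has length at least $1/|m|\geq\delta^{1/10}$. We apply \eqref{measure} and Fubini's theorem in the direction of that component. For $l$ parallel to $m$, we use the direction of $m$. This produces a point $\omega=\omega(I)$ of the cylinder at which
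\[
|e^{il\cdot\omega}-1|\geq
\begin{cases}
c\delta^{2/5}|l|^{-n}&\text{if $l\neq0$ is parallel to $m$},\\
c\delta^{1/5}|l|^{-n}&\text{if $l$ is not parallel to $m$.}
\end{cases}
\]
We use \eqref{invariant} at this point. The terms with $l$ not parallel to $m$ contribute at most $C\delta^{8/5}$. For $l$ parallel to $m$ we have $L''(l,l)\geq|l|^2/2$, so all the remaining terms of the sum are nonnegative. Keeping only $l=m$ and using \eqref{mean}, we get
\[
|m|^2|\hat w_t(m,I)|^2\leq C\delta^{4/3}\sin^2(m\cdot\omega/2)\leq C\delta^{4/3}|m|^2\delta^{4/5}.
\]
Thus $|\hat w_t(m,I)|\leq C\delta^{16/15}$. Replacing $I$ by $I_*$ costs at most $C\delta^{11/10}$, and \eqref{goal} follows. \qed

\subsection{Proof of Proposition \ref{small} for the length spectrum}
Assume (L), and let $Q=\lceil\delta^{-1/20}\rceil$. There is a frequency $\omega=\omega(I)\in\frac{2\pi}q\Z^d$ such that
\[
m\cdot\omega=m\cdot\omega(I_*),\qquad |I-I_*|\leq C/Q,\qquad q\leq C\delta^{-1/10}.
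\]
Indeed, if $m\neq0$ we choose an index $j$ with $|m_j|$ maximal, round the other components of $\omega(I_*)$ to $\frac{2\pi}Q\Z$, and solve for the $j$th. If $m=0$ we round all the components. On sequences with $\theta_q=\theta_0+q\omega$, consider the action
\[
\sum_{j=0}^{q-1}\big(J_j\cdot(\theta_{j+1}-\theta_j)+L(J_j)+w_t(\theta_j,J_j)\big).
\]
Its critical points are periodic orbits of $\Omega_t$. By \eqref{def w}, a critical value is the sum of $G$ along the orbit, which is the length of the orbit.

Fix $\theta_0=\theta$. When $w=0$, the action is critical in the other variables at $\theta_j=\theta+j\omega$, $J_j=I$, with a value $T$ independent of $\theta$. The linearized equations prescribe $\dot J_{j-1}-\dot J_j$ and $\dot\theta_{j+1}-\dot\theta_j+L''\dot J_j$, with $\dot\theta_0=\dot\theta_q=0$. Summing twice and using Lemma \ref{kolmogorov}, we see that the inverse Hessian has norm at most $Cq^2$ on $\ell^\infty$. As $q^4\delta$ is small, the contraction principle gives a unique critical point for $w_t$ within distance $Cq^2\delta$. It is smooth in $\theta$ and continuous in $t$, and its action $T_t(\theta)$ satisfies
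\[
\Big|T_t(\theta)-T-\sum_{j=0}^{q-1}w_t(\theta+j\omega,I)\Big|\leq Cq^5\delta^2\leq C\delta^{3/2}.
\]
The maximum and minimum of $T_t$ belong to $\Lsp(\Omega_t)$ and are continuous in $t$. By (L) they are constant. Evaluating them at $t=0$ with \eqref{w}, we find that $|\sum_jw_t(\theta+j\omega,I)|\leq C\delta^{3/2}$ for all $\theta$. The $m$th Fourier coefficient of this sum is $q\hat w_t(m,I)$. Replacing $I$ by $I_*$ costs at most $C\delta/Q$, and \eqref{goal} follows. \qed

\section{Converting the Resonance Conditions into a Quadric}\label{Converting}

\subsection{A sampling inequality}
The following is a form of the sampling theorem with a Gaussian convergence factor.

\begin{lemm}\label{sampling}
Let $s_0\in\R$ and $N\geq2$. Suppose that $f$ is holomorphic near the square $|\Re s-s_0|\leq N$, $|\Im s|\leq N$, and that $|f(s)|\leq Me^{|\Im s|}$ there. Then, with an absolute constant $C$,
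\[
|f(s_0)|\leq\sum_{j\in\Z,\ |j-s_0|\leq N}|f(j)|+CMe^{-N/4}.
\]
\end{lemm}

\begin{proof}
We may assume that $s_0\notin\Z$. Integrate
\[
f(s)\,\frac{\sin(\pi s_0)\,e^{-(s-s_0)^2/N}}{(s-s_0)\sin\pi s}
\]
around a rectangle. Its horizontal sides are $\Im s=\pm N$, and its vertical sides pass through half integers at distance between $N-1$ and $N$ from $s_0$. On this contour the integrand is at most
\[
CMN^{-1}\exp\big((2-\pi)|\Im s|-(\Re s-s_0)^2/N\big)\leq CMN^{-1}e^{-N/4}.
\]
The residue at $s_0$ is $f(s_0)$. The residue at an integer $j$ has modulus at most $|f(j)|$.
\end{proof}

\subsection{Compactness and analyticity}
For $g\in C(U_r)$, define a function on $\T^d$ by
\[
g^r(\psi)=g(\psi_1,r_2\cos\psi_2,\dots,r_d\cos\psi_d).
\]
The tori $u(\lambda)=(\lambda^2,r_2^2,\dots,r_d^2)$ all project onto $U_r$. The function $g^r$ is the pullback of $g$ to every one of them.

\begin{prop}\label{compact}
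Given $r$ and $\lambda_1>0$, there is a compact interval $\mathcal J\subset(0,\min(\lambda_1,\sqrt{a_0}))$ with the following property. For $g\in C(U_r)$, let $D(g)$ be the supremum of $|m|^{2d+2}|\hat g(m,u(\lambda))|$ over the twisting resonances $(m,u(\lambda))$ with $\lambda\in\mathcal J$. Then
\[
\|g^r\|_{H^d(\T^d)}\leq C\big(D(g)+\|g\|_\infty\big).
\]
If $D(g)=0$, then $g$ is real analytic in the interior of $U_r$.
\end{prop}

\begin{proof}
Let $\lambda_0$ be small, and use $\theta(\cdot\,;u(\lambda_0))$ as coordinates on $\T^d$. Let $V_\eta\subset T^*\T^d$ be the set of covectors whose components $m$ in these coordinates satisfy $|m\cdot\omega^0|>\eta|m|$.

When $\lambda_0=0$, formulas \eqref{angles} and \eqref{glancing} show that the $\psi$ components of the vector field $\omega^0\cdot\pa_\theta$ are a nonzero multiple of $\sigma^{-1}(1,0,\dots,0)^T$. Consider the $2^{d-1}$ maps $\iota$ which change the signs of some of $\psi_2,\dots,\psi_d$. By Lemma \ref{action angle}, the images of this vector field under the maps $\iota$ span every tangent space. By compactness, there is $\eta>0$ such that the sets $\iota^*V_{2\eta}$ cover $T^*\T^d\setminus0$ for all small $\lambda_0$. Note that $g^r\circ\iota=g^r$.

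Fix this $\eta$, and let $m\in\Z^d$ be large with $|m\cdot\omega^0|\geq\eta|m|$. The function
\[
\hat g(m,u(\lambda))=\frac1{(2\pi)^d}\int_{\T^d}g^r(\psi)\,e^{-im\cdot\theta(\psi;u(\lambda))}\det\frac{\pa\theta}{\pa\psi}\,d\psi
\]
is holomorphic in the disk $|\lambda-\lambda_0|<\lambda_0/2$. Because $\theta$ depends on $\lambda$ only through $\lambda^2$, we have $|\Im\theta|\leq C\lambda_0|\Im\lambda|$ there. Put $s(\lambda)=m\cdot\omega(u(\lambda))/2\pi$. If $\lambda_0$ is small in terms of $\eta$, then by \eqref{glancing} the ratio of $s'$ to $m\cdot\omega^0/2\pi$ is within $1/10$ of $1$ on the disk. Thus $s$ is univalent, and its image contains a square about $s(\lambda_0)$ of half side $N=c|m|$. Moreover $|\Im s|\geq\eta|m||\Im\lambda|/8$. For small $\lambda_0$ we conclude that
\[
|\hat g(m,u(\lambda))|\leq C\|g\|_\infty e^{|\Im s(\lambda)|}.
\]
The integer values of $s$ are attained in $\mathcal J=[\lambda_0/2,3\lambda_0/2]$, at resonances which are twisting if $\lambda_0$ is small. We now fix $\lambda_0$. Lemma \ref{sampling} gives
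\begin{equation}\label{cone}
|\hat g(m,u(\lambda_0))|\leq C|m|^{-2d-1}D(g)+Ce^{-c|m|}\|g\|_\infty,\qquad |m\cdot\omega^0|\geq\eta|m|>0 .
\end{equation}

Let $\chi(D_\theta)$ be a Fourier multiplier of order zero. We take $\chi\geq0$ to be supported in $V_\eta$ and equal to $1$ on $V_{2\eta}$ at large frequencies. By \eqref{cone}, $\|\chi(D_\theta)g^r\|_{H^d}\leq C(D(g)+\|g\|_\infty)$. Since $g^r$ is invariant, the same bound holds for $\sum_\iota\iota^*\chi(D_\theta)\iota^*g^r$. The operator in this sum is elliptic, and the first assertion follows.

Suppose that $D(g)=0$. By \eqref{cone}, the part of the Fourier series of $g^r$ with frequencies in $V_\eta$ is analytic. The rest has no analytic wave front set in $V_\eta$ by \cite[Lemma 8.4.17]{Ho}. The analytic wave front set of $g^r$ is invariant under each $\iota$ by \cite[Theorem 8.5.1]{Ho}, and so it is empty. Thus $g^r$ is analytic, and $g$ is analytic wherever all $|y_j|<r_j$.
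\end{proof}

\subsection{Proof of Theorem \ref{linear}}
We prove a slightly stronger statement, in which (i) is replaced by
\begin{equation}\label{conditions}
\hat g(m,u)=0\quad\text{for all twisting resonances with }u\in\mathcal U_r,\ \lambda<\lambda_1 .
\end{equation}
The main step is the following lemma, whose proof is postponed to Section \ref{proof of lemma}.

\begin{lemm}\label{jet}
Let $g$ be real valued, analytic near $\Gamma$, and satisfy \eqref{conditions}. Suppose that
\[
g=\sum_{|\kappa|=k}g_\kappa(\phi)y^\kappa+O(|y|^{k+1}),\qquad \kappa=(\kappa_2,\dots,\kappa_d).
\]
Then each function $\mu_1\,g_\kappa\prod_{j\geq2}(a_j-\mu_1)^{-\kappa_j/2}$ is a trigonometric polynomial in $\phi$ of degree at most $2-k$. In particular, it vanishes if $k\geq3$.
\end{lemm}

\begin{prop}\label{classification}
Every $g\in\mathcal Q$ satisfies $\hat g(m,u)=0$ at all resonances. Conversely, a real function $g\in C(U_r)$ satisfying \eqref{conditions} is the restriction of an element of $\mathcal Q$. If also $\hat g(0,u)=0$ for all $u\in\mathcal U_r$ with $\lambda<\lambda_1$, this element lies in $\mathcal Q_0$.
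\end{prop}

\begin{proof}
Let $g\in\mathcal Q$ correspond to a smooth family of ellipsoids $E_s$. The caustic parameters of a line depend smoothly on $s$ near any of our tori. Hence the billiard map of $E_s$ has first integrals $I+sI^1(\theta,I)+O(s^2)$. Differentiating their invariance and using \eqref{first variation} gives
\[
I^1(\theta+\omega,I)-I^1(\theta,I)=-2\sqrt{R(0)}\,\pa_\theta\big[g(x(\theta,u))\big].
\]
At a resonance the $m$th Fourier coefficient of the left side vanishes, so $\hat g(m,u)=0$.

Now suppose that $g$ satisfies \eqref{conditions}. It is analytic in the interior of $U_r$ by Proposition \ref{compact}. If $g$ vanishes to order $k\leq2$ on $\Gamma$, then Lemma \ref{jet} and \eqref{near Gamma} show that it has the same terms of order $k$ as a function
\[
\frac1\Pi\sum_{|\kappa|=k}F_\kappa(x_0,x_1)\,x_2^{\kappa_2}\cdots x_d^{\kappa_d},\qquad\deg F_\kappa\leq2-k .
\]
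This function lies in $\mathcal Q$, so subtracting it preserves \eqref{conditions}. After doing so for $k=0,1,2$, we are left with a function vanishing to third order on $\Gamma$. By Lemma \ref{jet} it vanishes to infinite order, and by analyticity it is zero on $U_r$.

The projection of the measure $d\theta$ to $\pa E$ is invariant under the coordinate reflections. Thus the elements of $\mathcal Q_0$ have mean zero, and for the last assertion we may assume that $g=\sum_k\gamma_kx_k^2/\Pi$. Letting $u_2,\dots,u_d\to0$ in $\hat g(0,u)=0$ gives
\[
\int_0^{2\pi}\frac{\gamma_0a_0\cos^2\phi+\gamma_1a_1\sin^2\phi}{\mu_1\sqrt{\mu_1-\lambda^2}}\,d\phi=0
\]
for all small $\lambda$. As in \cite{GM}, we expand in $\lambda^2$. The numerator is a function of $\mu_1$ which is orthogonal to $\mu_1^{-3/2-j}$ for all $j\geq0$. It vanishes by the Weierstrass theorem, so $\gamma_0=\gamma_1=0$. Next fix $j\geq2$ and let $u_l\to0$ for all $l\geq2$ other than $j$. The mean tends to a positive multiple of $\gamma_j$, so $\gamma_j=0$.
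\end{proof}

Since $\rho\sin\vartheta=\sqrt{R(0)}\,g$, Proposition \ref{classification} contains Theorem \ref{linear}.

\section{Proof of Theorems \ref{main} and \ref{length}}\label{Proofs}

The hypothesis of Theorem \ref{main} implies (S), by Weyl's law. That of Theorem \ref{length} implies (L), since $\Lsp(E)$ has measure zero by Sard's theorem. Choose $t_1>0$ such that $\pa\Omega_t$ is positively curved for $t\leq t_1$.

\begin{lemm}\label{band}
For every $r$ and every $t\leq t_1$, the boundary $\pa\Omega_t$ contains a congruent copy of $U_r$.
\end{lemm}

\begin{proof}
Fix $r$. The set of such $t$ is closed and contains $0$. It suffices to show that if it contains some $T<t_1$, then it contains an interval $[T,T+\tau]$. We shift $T$ to $0$ and apply a rigid motion, so that $U_r\subset\pa\Omega_0$. For small $t$, we are then in the setting of Section \ref{Variation}.

Infinitesimal rigid motions correspond bijectively to the restrictions to $U_r$ of elements of $\mathcal Q_0$. By the implicit function theorem, we can move $\Omega_t$ by a continuous family of rigid motions, equal to the identity at $t=0$, so that
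\begin{equation}\label{slice}
g_t\perp\mathcal Q_0\quad\text{in }L^2(U_r).
\end{equation}
We claim that now $\epsilon(\tau)=0$ for small $\tau>0$, which proves the lemma.

If not, take $\tau_i\downarrow0$, and let $s_i\leq\tau_i$ be a time at which the maximum defining $\epsilon(\tau_i)>0$ is attained. Put $G_i=g_{s_i}/\epsilon(\tau_i)$, so that $\max_{U_r}|G_i|=1$. Apply Proposition \ref{small} with $\mathcal K=\{u(\lambda):\lambda\in\mathcal J\}$, where $\mathcal J$ comes from Proposition \ref{compact}. It gives $D(G_i)\leq C\epsilon(\tau_i)^{0.03}\to0$. Hence the functions $G_i^r$ are bounded in $H^d(\T^d)$, which embeds compactly in $C(\T^d)$. A subsequence of the $G_i$ therefore converges uniformly on $U_r$ to a function $G_\infty$ with $\max|G_\infty|=1$.

Now apply Proposition \ref{small} to each point $u\in\mathcal U_r$ separately. It shows that $\hat G_\infty(m,u)=0$ for $m=0$ and at every twisting resonance. By Proposition \ref{classification}, $G_\infty\in\mathcal Q_0$. By \eqref{slice}, $G_\infty\perp\mathcal Q_0$. So $G_\infty=0$, a contradiction.
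\end{proof}

The time $t_1$ in Lemma \ref{band} does not depend on $r$. Fix $t\leq t_1$ and let each $r_j$ increase to $\sqrt{a_j-a_{j-1}}$. The rigid motions which take $U_r$ into $\pa\Omega_t$ have a convergent subsequence. The limit takes a dense subset of $\pa E$ into $\pa\Omega_t$, and hence takes $\pa E$ onto $\pa\Omega_t$. Thus $\Omega_t$ is congruent to $E$ for $t\leq t_1$.

The same argument can be started at any time at which $\Omega_t$ is congruent to $E$, and the set of these times is closed. It is therefore all of $[0,1]$. This proves Theorems \ref{main} and \ref{length}. \qed

\section{Proof of Lemma \ref{jet}}\label{proof of lemma}

We first pass to the limit in which the tori collapse onto $\Gamma$. We then continue the coefficient $g_\kappa$ to the complexification of $\Gamma$, which is a sphere, and determine its singularities.

\subsection{Notation}
Throughout this section $u_2=\dots=u_d=0$ unless stated otherwise. We write $\mu=\mu_1$, $\theta=\theta_1$ and $\omega=(\omega_1,\omega')$. The nonzero entries of $\sigma$ are now
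\[
\sigma_{11}=\frac{-1}{2\sqrt{\mu-\lambda^2}},\qquad \sigma_{j1}=-\frac{\sqrt{\mu-\lambda^2}}{2(a_j-\mu)},\qquad\sigma_{jj}=\frac{b_j}2,\qquad b_j^2=\frac{a_j-\lambda^2}{(a_j-a_0)(a_j-a_1)} .
\]
By \eqref{angles}, we have $\theta_j=\psi_j+\beta_j$ for $j\geq2$, where $\beta_j$ is a $\pi$-periodic function of $\phi$, and
\begin{equation}\label{limit angles}
d\theta=\frac{\gamma_1(\lambda^2)\,d\phi}{\sqrt{\mu-\lambda^2}},\qquad
d\beta_j=-\frac{\sqrt{\mu-\lambda^2}}{b_j(a_j-\mu)}\,d\phi+\gamma_j(\lambda^2)\,d\theta .
\end{equation}
The coefficients $\gamma_j$ are analytic and $\gamma_1>0$. Since $\bar\sigma$ is triangular and $\bar\sigma_{11}<0$, formula \eqref{glancing} gives $\omega_1^0>0$.

Let $\mathbf K$ and $\mathbf K'$ be the complete elliptic integrals for the modulus whose square is $(a_1-a_0)/(a_1-\lambda^2)$. In terms of Jacobi functions of $2\mathbf K\theta/\pi$, the first equation in \eqref{limit angles} says that
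\[
z:=e^{i\phi}=\operatorname{cn}+i\operatorname{sn},\qquad \mu=\lambda^2+(a_1-\lambda^2)\operatorname{dn}^2 .
\]
Thus $z=z_\lambda(\theta)$ is a holomorphic map from $\CC$ to the Riemann sphere, branched only where $\mu=\lambda^2$. On the sphere,
\[
\mu=\tfrac12(a_0+a_1)+\tfrac14(a_1-a_0)(z^2+z^{-2}).
\]
This function has double poles at $0$ and $\infty$, and four simple zeros. Two of the zeros, $\pm z_*$, lie on the imaginary axis in the unit disk, and we take $\Im z_*>0$. The part of the disk where $\mu\in[-\infty,0]$ is the segment $\mathcal C=[-z_*,z_*]$.

Since $d\phi^2=d\mu^2/(4(\mu-a_0)(a_1-\mu))$, the residues of $d\beta_j$ at the points where $\mu=a_j$ are $\pm i/2$. It has no other poles in the $\theta$ plane. Hence the two functions $\sqrt{a_j-\mu}\,e^{\mp i\beta_j}$ are meromorphic in $\theta$. Their poles are simple and are those of $\mu$, and exactly one of them vanishes at each zero of $a_j-\mu$. Fix $\kappa$ with $|\kappa|=k$ and put
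\[
Y^\pm(\theta,\lambda)=e^{\mp i\kappa\cdot\beta}\prod_{j\ge2}(a_j-\mu)^{\kappa_j/2},\qquad f=g_\kappa\prod_{j\ge2}(a_j-\mu)^{-\kappa_j/2}.
\]
The functions $Y^\pm$ are meromorphic and $\pi$-periodic. They have poles of order $k$ at the poles of $\mu$, and no others. As the $a_j$ are distinct, they have no common zero. We regard $f$ as a function of $z$ on the unit circle. We must show that $\mu f$ is a Laurent polynomial of degree at most $2-k$.

\subsection{The limiting equations}

\begin{lemm}\label{twisted}
There are $q_0$ and $\lambda_2>0$ such that, for either choice of sign,
\begin{equation}\label{star}
\int_0^{2\pi}f(z_\lambda(\theta))\,Y^\pm(\theta,\lambda)\,e^{iq\theta}d\theta=0
\end{equation}
whenever $q\in\Z$, $|q|\geq q_0$, $0<\lambda<\lambda_2$ and $q\omega_1(\lambda)\mp\kappa\cdot\omega'(\lambda)\in2\pi\Z$.
\end{lemm}

\begin{proof}
Take $m=(-q,\pm\kappa)$. For large $|q|$ and small $u_2,\dots,u_d$, we have $|m\cdot\omega^0|\geq\eta|m|$ with a fixed $\eta>0$. So for small $\lambda$, the derivative $\pa_\lambda(m\cdot\omega)$ is nonzero and the resonances with index $m$ are twisting. Set $u_j=s^2\varrho_j^2$, with $\varrho_j>0$ arbitrary. By the implicit function theorem, the given $\lambda$ is a limit of resonant values as $s\to0$. Divide \eqref{conditions} by $s^k$ and let $s\to0$. The result is a polynomial in $\varrho$ which vanishes identically. Its coefficient of $\varrho^\kappa$ is a constant multiple of the integral \eqref{star}. The constant is nonzero, since $\int_0^{2\pi}\cos^{\kappa_j}\psi\;e^{\mp i\kappa_j\psi}d\psi\neq0$.
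\end{proof}

The even part of $f$ under $z\mapsto-z$ contributes to \eqref{star} only for even $q$, and the odd part only for odd $q$. So each part satisfies \eqref{star}, and we assume from now on that $f$ is even or odd.

\subsection{Analytic continuation}

\begin{lemm}\label{continuation}
The function $f$ continues holomorphically along every path in the sphere which starts on the unit circle and avoids the zeros of $\mu$. Every branch vanishes to order at least $k$ at $z=0$ and at $z=\infty$.
\end{lemm}

\begin{proof}
Let $v$ denote the angle $\theta$ for $\lambda=0$, and let $Z\subset\CC$ be the discrete set of $v$ at which $\mu=0$. Put $H(v)=f(z_0(v))Y^\pm(v,0)$. The map $z_0$ is a covering from $\CC\setminus Z$ onto the sphere minus the zeros of $\mu$. By the properties of $Y^\pm$, it suffices to show that for both signs $H$ extends holomorphically to the universal cover $\mathcal X$ of $\CC\setminus Z$.

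Comparing the angles at a fixed $\phi$, we get from \eqref{limit angles} that
\[
\frac{\pa\theta}{\pa v}=\frac{\gamma_1(\lambda^2)}{\gamma_1(0)}\Big(1-\frac{\lambda^2}\mu\Big)^{-1/2}.
\]
So on each compact subset of $\mathcal X$, the difference $\theta-v$ is holomorphic in $(v,\lambda^2)$ for small $\lambda$, and it is $O(\lambda^2)$. The same holds for $\beta_j-\beta_j|_{\lambda=0}$, because the residues of $d\beta_j$ at $\mu=a_j$ do not depend on $\lambda$.

The equation $q\omega_1\mp\kappa\cdot\omega'=2\pi$ defines $\lambda$ as a holomorphic function of $1/q$ which vanishes at $0$. For negative $q$ the solution is negative, but then $|\lambda|$ is also resonant, as $\omega$ is odd. For this $\lambda$, the function $q(\theta-v)$ is holomorphic in $1/q$ and vanishes at $0$. Changing variables in \eqref{star} therefore gives
\begin{equation}\label{rows}
\sum_{l\geq0}q^{-l}\int_0^{2\pi}V_l(v)H(v)e^{iqv}dv=0\qquad(|q|\geq q_1)
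\end{equation}
for large $q_1$. Here $V_0=1$, and the $V_l$ are periodic on $\R$ and holomorphic on $\mathcal X$. On each compact set they satisfy a bound $|V_l|\leq M^l$. Let $M$ be the constant for the real axis and take $q_1\geq2M$.

Let $F_l(v)=\frac1{2\pi}\sum_{|q|\geq q_1}q^{-l}e^{-iqv}\int_0^{2\pi}V_lHe^{iqv'}dv'$. Then \eqref{rows} says that $\sum_lF_l=0$. Also $(i\pa_v)^lF_l=V_lH-T_l$, where $T_l$ is a trigonometric polynomial of degree less than $q_1$ with coefficients $O(M^l)$. For $j<l$, the Cauchy--Schwarz inequality gives $|F_l^{(j)}(0)|\leq CM^lq_1^{\,j+1-l}$, and hence $\sum_{l>j}|F_l^{(j)}(0)|\leq CM^{j+1}$.

Write each $F_l$ with $l\ge1$ as its Taylor polynomial of degree $l-1$ at $0$ plus the integral remainder, and sum over $l$. By the bounds just given, the Taylor polynomials and the terms containing $T_l$ add up to an entire function. We obtain
\[
H(v)+\int_0^v\Big(\sum_{l\geq1}\frac{(-i)^l(v-v')^{l-1}}{(l-1)!}V_l(v')\Big)H(v')\,dv'=\mathcal E(v),\qquad v\in\R,
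\]
with $\mathcal E$ entire. The kernel of this Volterra equation is holomorphic on $\mathcal X\times\mathcal X$. Its Neumann series converges locally uniformly on $\mathcal X$, and by uniqueness the sum agrees with $H$ on $\R$.
\end{proof}

In particular, $f$ is holomorphic and single valued in the unit disk minus $\mathcal C$, since this is an annulus bounded on one side by the unit circle. We now work with this branch.

\subsection{Cancellation of singularities}
Let $\lambda>0$ be small and put $\theta_*=\frac\pi2(1+i\mathbf K'/\mathbf K)$. The elliptic function $\mu(\theta)$ has order two, has real period $\pi$, and is even about $\theta_*$. On the real axis it runs twice per period over $[a_0,a_1]$. On the line $\Im\theta=\Im\theta_*$ it runs twice per period over $[-\infty,\lambda^2]$, with $\mu(\theta_*)=\lambda^2$. Therefore $z_\lambda$ maps the strip $0<\Im\theta<\Im\theta_*$ into the unit disk minus $\mathcal C$.

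Modulo $\pi$, the function $\mu$ has two zeros $\theta_-$ and $\theta_+$ on the upper edge of the strip. They lie symmetrically to the left and right of $\theta_*$, and both are mapped to $z_*$. We claim that
\begin{equation}\label{step}
\theta_+-\theta_-=\omega_1,\qquad\beta(\theta_+)-\beta(\theta_-)=\omega' .
\end{equation}
Indeed, $(d\theta,d\beta)=\nabla_I(\xi_1d\phi)=\pm\nabla_Ip(\mu)\,d\mu$. From $\theta_-$ to $\theta_+$, the variable $\mu$ goes from $0$ to $\lambda^2$ and returns on the other sheet. The increment of $(\theta,\beta)$ is thus $\pm\omega$ by \eqref{omega}, and the first component shows that the sign is plus.

Let $H(\theta,\lambda)=f(z_\lambda(\theta))Y^+(\theta,\lambda)$. For small $s$ with $\Im s<0$, define
\[
\mathcal H(s,\lambda)=H(\theta_-+s,\lambda)+e^{i\kappa\cdot\omega'}H(\theta_++s,\lambda).
\]

\begin{lemm}\label{cancel}
For each small $\lambda_0>0$, the function $\mathcal H$ extends holomorphically to a neighborhood of $(0,\lambda_0)$ in $\CC^2$.
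\end{lemm}

\begin{proof}
Both maps $s\mapsto z_\lambda(\theta_\pm+s)$ are locally biholomorphic at $0$ and depend holomorphically on $\lambda$. By Lemma \ref{continuation}, there is a small $s_0>0$ such that $\mathcal H$ is holomorphic for $\lambda$ in a complex disk about $\lambda_0$ and $s$ on the universal cover of $0<|s|<2s_0$. Let $\mathcal L$ be a contour which descends from $is_0$ on the left side of the segment $[0,is_0]$, passes below $0$, and returns to $is_0$ on the right side. For $q>0$ put
\[
\mathcal I(q,\lambda)=\int_{\mathcal L}\mathcal H(s,\lambda)e^{iqs}ds .
\]
Since $\mathcal L$ can pass arbitrarily close to $0$, for every $\eta>0$ we have
\begin{equation}\label{subexp}
|\mathcal I(q,\lambda)|\leq C_\eta e^{\eta q},
\end{equation}
uniformly on a disk about $\lambda_0$.

Let $q$ have the parity of $f$, so that $He^{iq\theta}$ is $\pi$-periodic. Let $\lambda$ be real and close to $\lambda_0$, with $q\omega_1-\kappa\cdot\omega'\in2\pi\Z$. By Lemma \ref{continuation}, we can push the contour in \eqref{star} up to $\Im\theta=\Im\theta_*+s_0$, leaving loops around the vertical segments issuing from the points $\theta_\pm+\pi\Z$. By \eqref{step} we have $e^{iq(\theta_+-\theta_-)}=e^{i\kappa\cdot\omega'}$. So the two loops in a period contribute $e^{iq\theta_-}\mathcal I(q,\lambda)$, and \eqref{star} gives
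\[
|\mathcal I(q,\lambda)|\leq Ce^{-s_0q}.
\]

Now apply Lemma \ref{sampling} in the variable $(q\omega_1-\kappa\cdot\omega')/2\pi$. For large $q$ this is univalent on a fixed disk about $\lambda_0$, with derivative comparable to $q$, so we can take $N=cq$. Using \eqref{subexp} with $\eta$ small, we find that $\mathcal I(q,\lambda)$ decays exponentially in $q$, uniformly for \emph{all} real $\lambda$ near $\lambda_0$. By \eqref{subexp} and the two constants theorem, the same holds on a smaller complex disk.

Fix $q_2>0$ of the parity of $f$. For $s$ with imaginary part smaller than that of every point of $\mathcal L$,
\[
\sum_{q=q_2,\,q_2+2,\dots}\mathcal I(q,\lambda)e^{-iqs}=\int_{\mathcal L}\mathcal H(s',\lambda)\frac{e^{iq_2(s'-s)}}{1-e^{2i(s'-s)}}\,ds' .
\]
By the exponential decay, the left side is holomorphic near $(0,\lambda_0)$. On the right, we deform $\mathcal L$ with fixed endpoints to the circle $|s'|=s_0$. The pole at $s'=s$ contributes a nonzero constant times $\mathcal H(s,\lambda)$, and the remaining integral is holomorphic for $|s|<s_0$.
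\end{proof}

\begin{lemm}\label{pole}
The function $f$ has at most simple poles at $\pm z_*$.
\end{lemm}

\begin{proof}
By parity it is enough to consider $z_*$, where $\mu$ is a local coordinate. Put $F(\mu)=f\prod_j(a_j-\mu)^{\kappa_j/2}$ and $\mu_\pm(s,\lambda)=\mu(\theta_\pm+s)$. Lemma \ref{cancel} says that
\begin{equation}\label{pair}
F(\mu_-)+e^{i\chi}F(\mu_+)\quad\text{is holomorphic near }(0,\lambda_0),
\end{equation}
where $\chi=\kappa\cdot(\omega'-\beta(\theta_++s)+\beta(\theta_-+s))$. By \eqref{step}, $\chi$ vanishes at $s=0$. So does $\pa_s\chi$, because $d\beta/d\theta$ is a function of $\mu$. Hence $\chi=\mu_-^2\chi_1$ with $\chi_1$ holomorphic.

Write $\mu_+=\alpha_1s+\alpha_2s^2+\cdots$. Since $\mu_-(s)=\mu_+(-s)$, the function
\[
\upsilon=(\mu_++\mu_-)/\mu_-^2
\]
is holomorphic, and it equals $2\alpha_2/\alpha_1^2$ at $s=0$. As $\lambda\to0$, the points $\theta_\pm$ merge into a double zero of $\mu$. Then $\alpha_1\to0$, while $\alpha_2$ has a nonzero limit. Thus $\upsilon(0,\lambda)$ is not constant, and we can choose $\lambda_0$ so that $(\mu_-,\upsilon)$ are coordinates near $(0,\lambda_0)$.

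In these coordinates $\mu_+=-\mu_-+\upsilon\mu_-^2$. Differentiating \eqref{pair} in $\upsilon$ shows that
\[
\mu_-^2\big(F'(\mu_+)+i(\pa_\upsilon\chi_1)F(\mu_+)\big)
\]
is holomorphic. Now fix $\upsilon$ and use $\mu_+$ as the variable. We see that $F'+\alpha F$ has at most a double pole at $0$, for some holomorphic function $\alpha$. Integrating, we get
\[
F(\mu)=\frac{C_1}\mu+C_2\,\Theta(\mu)\log\mu+(\text{holomorphic}),
\]
where $\Theta$ is holomorphic and $\Theta(0)=1$. When $s$ goes once around $0$, the function in \eqref{pair} changes by $2\pi iC_2(\Theta(\mu_-)+e^{i\chi}\Theta(\mu_+))$. The last factor equals $2$ at $s=0$, so $C_2=0$.
\end{proof}

We can now finish the proof of Lemma \ref{jet}. By Lemma \ref{continuation}, the function $f$ continues across the interior of $\mathcal C$ from either side. By Lemma \ref{pole}, the two continuations agree near the endpoints, and hence along the whole segment. So $f$ is meromorphic in the unit disk. Its only possible poles are simple ones at $\pm z_*$, and it vanishes to order at least $k$ at $0$. Since $f$ is real on the unit circle, the corresponding statements hold outside the disk by reflection. Therefore $\mu f$ is holomorphic on $\CC\setminus0$, and it is $O(|z|^{k-2})$ at $0$ and $O(|z|^{2-k})$ at $\infty$. It is thus a Laurent polynomial of degree at most $2-k$, and is zero if $k\geq3$. \qed

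\end{document}
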